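# Maxwell's count is exact for random graphs in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge2$. We find the exact step at which the random graph process acquires a giant rigid component in $\mathbb R^d$. With high probability it is the first step at which the $(d+1)$-core has as many edges as Maxwell's count requires. At that step the whole core is rigid, and one step earlier no rigid subgraph has more than three vertices. We also determine when the core is globally rigid, and prove that random $2d$-regular graphs are globally rigid in $\mathbb R^d$. These results settle conjectures of Kasiviswanathan–Moore–Theran, Lew–Nevo–Peled–Raz, Krivelevich–Lew–Michaeli and Gruda–Peled. The main new tool is deterministic: a rigidity circuit of large girth has average degree at least $2d-o(1)$.

## 1. Introduction

Throughout, $d\ge2$ is fixed, $D=\binom{d+1}2$, and rigidity means generic rigidity in $\mathbb R^d$. We write $\operatorname{rk}G$ for the rank of the generic rigidity matrix, and "whp" for "with probability tending to 1". For a graph with $v(G)$ vertices and $e(G)$ edges put
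$$\operatorname{ex}(G)=e(G)-d\,v(G),\qquad s(G)=\operatorname{ex}(G)+D.$$
Maxwell's count says that a rigid graph on at least $d$ vertices has $s(G)\ge0$. For $d\ge3$ no combinatorial characterization of rigidity is known.

The *core* of a graph is its largest subgraph of minimum degree at least $d+1$. The *extended core*, or $((d+1)+d)$-core, is obtained from it by repeatedly adding vertices with at least $d$ neighbours in the current subgraph.

Let $\psi_j(x)=\mathbb P(\mathrm{Po}(x)\ge j)$. For $\rho\ge d$ define $\lambda>0$, $c$ and $\theta$ by
$$\lambda\psi_d(\lambda)=2\rho\,\psi_{d+1}(\lambda),\qquad c=\frac{\lambda}{\psi_d(\lambda)},\qquad \theta=\frac{d\,\mathbb P(\mathrm{Po}(\lambda)=d)}{\psi_d(\lambda)}.\tag{1}$$
Whp the core of $G(n,c/n)$ has $(\psi_{d+1}(\lambda)+o(1))n$ vertices and $\rho+o(1)$ edges per vertex [PSW]. The parameter $c$ increases with $\rho$. Its value $c_d$ at $\rho=d$ is the $d$-orientability threshold [CSW, FR]. For example, $c_2\approx3.588$ and $c_3\approx5.755$.

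### Previous results

- Kasiviswanathan, Moore and Theran [KMT] proved that for $d=2$ a giant rigid component appears at $c_2$ and covers almost all of the extended core; see also [BLM]. They conjectured that for $c>c_2$ the whole extended core is rigid and the core is globally rigid.
- Lew, Nevo, Peled and Raz [LNPR] conjectured that the extended core is rigid for $c>c_d$ in every dimension.
- Peled [P] proved that for $c<c_d$ the graph is independent and has no rigid subgraph on more than three vertices. For $c>c_d$ he found the rank up to $o(n)$, and a giant clique in the rigidity *closure*. For $d\ge3$, a giant rigid *subgraph* was known only for sufficiently large $c$ [KLM1, KLM2].
- Krivelevich, Lew and Michaeli conjectured that random $k$-regular graphs are rigid for $k\ge2d$ [KLM1]. This was known for $d=2$ [JSS] and for $k\ge501d$ [KLM2]. Peled [P] showed that the rank is $dn-o(n)$.
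- Gruda and Peled [GP] proved that a uniform graph with $N$ vertices, $dN-D$ edges and minimum degree at least $d+1$ is rigid with probability $e^{-o(N)}$. They conjectured that the probability is $1-o(1)$.

### New results

Let $(G_m)$ be the random graph process on $n$ vertices, and let $K_m$ be the core of $G_m$. Let $\tau$ be the first $m$ with $K_m\ne\emptyset$ and $s(K_m)\ge0$.

**Theorem 1.** Whp $\tau=(c_d/2+o(1))n$ and the following hold.

(a) $G_{\tau-1}$ has no rigid subgraph on more than three vertices.

(b) $K_\tau$ is minimally rigid. The extended core of $G_\tau$ is rigid and contains every rigid subgraph on more than three vertices.

Let $\mathcal K(N,M)$ be the set of graphs on $[N]$ with $M$ edges and minimum degree at least $d+1$. A vertex is *light* if its degree is $d+1$. A cycle is *light* if all its vertices are.

**Theorem 2.** Let $G$ be uniform in $\mathcal K(N,M)$, where $(d-o(1))N\le M=O(N)$. Whp:

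(a) $\operatorname{rk}G=\min(M,\,dN-D)$;

(b) $G$ is globally rigid if and only if $M>dN-D$ and $G$ has no light cycle.

**Corollary 3.**

(a) For every sequence $m=O(n)$, whp $\operatorname{rk}G_m=m-\max(0,s(K_m))$, where $s(\emptyset)=0$.

(b) For fixed $c>c_d$, whp the core and the extended core of $G(n,c/n)$ are rigid.

(c) For fixed $c>c_d$, the probability that the core is globally rigid tends to $\sqrt{1-\theta}\,\exp(\theta/2+\theta^2/4)$.

The limit in (c) lies strictly between 0 and 1. So the first conjecture of [KMT] is true in every dimension, and the second is false. For $d=2$ the limit approaches about $0.91$ as $c\downarrow c_2$.

**Theorem 4.** For fixed $k\ge2d$, a uniformly random $k$-regular graph is whp rigid and globally rigid.

**Theorem 5.** For every $\varepsilon>0$ there is $g$ with the following property. If $G$ has girth greater than $g$ and every subgraph $H$ has $e(H)\le(d-\varepsilon)v(H)$, then $\operatorname{rk}G=e(G)$.

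In particular, every graph of maximum degree $2d-1$ and large girth is independent. No $2d$-regular graph is.

**Method.** A rank estimate with error $o(n)$ cannot detect a single stress. However, a stress at a *generic* configuration imposes an extra equation on the motions around every vertex of its support. In a sparse graph of large girth, one stress would therefore cause a discrepancy of linear size, which can be excluded (Section 3). It follows that any stress in our random graphs covers almost all edges. Resampling one edge then shows that almost all distances are infinitesimally fixed, and we absorb the remaining vertices (Sections 5 and 6).

## 2. Rigidity preliminaries

For $p:V\to\mathbb R^d$, the rigidity matrix $R(p)$ maps $u:V\to\mathbb R^d$ to $(\langle p_x-p_y,u_x-u_y\rangle)_{xy\in E}$. Its rank is largest at generic $p$, and $p$ is generic unless we say otherwise.

*Motions* are elements of the kernel, and *stresses* are elements of the left kernel. The graph is *independent* if it has no nonzero stress. It is *rigid* if every motion is *trivial*, meaning an infinitesimal isometry. For $v(G)\ge d$ this is equivalent to $\operatorname{rk}G=d\,v(G)-D$ [AR]. A pair of vertices is *linked* if adding it as an edge does not raise the rank. We use the following standard facts.

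**(R1)** Deleting a vertex of degree $j\le d$ lowers the rank by exactly $j$. Hence $e-\operatorname{rk}$ is the same for a graph and its core.

**(R2)** An edge $e$ is *stressed* if some stress is nonzero on it, or equivalently if $e$ is linked in $G-e$. Let $Z(G)$ be the graph formed by the stressed edges. Then $\operatorname{rk}G=\operatorname{rk}Z(G)+e(G)-e(Z(G))$. The graph $Z(G)$ is *fully stressed*: it has no isolated vertex and has a nowhere-zero stress. A fully stressed graph has minimum degree at least $d+1$.

**(R3)** A *cluster* is a set of at least $d$ pairwise linked vertices. Equivalently, every motion agrees on it with a trivial motion. A vertex linked to $d$ vertices of a cluster can be added to the cluster.

Applying (R3) to $d$ random vertices gives:

**(R4)** If all but $o(N^2)$ pairs in an $N$-vertex graph are linked, then there is a cluster of size $N-o(N)$.

The next identity is due to Connelly [C].

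**Lemma 6.** If $\omega$ is a stress and $u$ is a motion, then $\sum_{y\sim x}\omega_{xy}(u_x-u_y)=0$ for every vertex $x$.

*Proof.* The rank of $R$ is constant near $p$. So for any $q$, the motion $u$ extends to a smooth family $u(t)$ with $R(p+tq)u(t)=0$. Differentiating at $0$ and multiplying by $\omega^T$ gives $\omega^TR(q)u=0$. Since $R(q)u=R(u)q$ and $q$ is arbitrary, $\omega^TR(u)=0$. ∎

A graph is *globally rigid* if its edge lengths at a generic $p$ determine $p$ up to isometry. We use two known results.

- (Hendrickson [H]) A globally rigid graph on at least $d+2$ vertices stays rigid when any edge is deleted.
- (Tanigawa [T, Lemma 4.1]) Suppose that $\deg v\ge d+1$, that $G-v$ is rigid, and that $G-v$ with a clique added on the neighbours of $v$ is globally rigid. Then $G$ is globally rigid.

A vertex is *simplicial* if its neighbours form a clique. Suppose $G$ has minimum degree at least $d+1$ and is not globally rigid. Let $\bar G$ be a maximal supergraph on the same vertices that is not globally rigid. Then $\bar G$ is not complete, and
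$$\bar G-v\text{ is rigid}\ \Longrightarrow\ v\text{ is simplicial in }\bar G.\tag{2}$$
Indeed, otherwise completing the neighbourhood of $v$ gives a globally rigid graph, by maximality. Deleting the now simplicial vertex $v$ preserves global rigidity. Tanigawa's lemma would then make $\bar G$ globally rigid.

## 3. Stresses in graphs of large girth

For $S\subseteq V(G)$, let $f(S)$ be the dimension of the space of motions vanishing outside $S$. Let $i(S)$ be the number of edges meeting $S$, and put
$$\operatorname{def}(S)=\max_{T\subseteq S}\,(d|T|-i(T)).$$
Counting equations gives $f(S)\ge\operatorname{def}(S)$.

We first prove an approximate converse. Rank estimates of this type were obtained in [P] for Galton–Watson local limits. Our proof is different. It combines the random signs of Godsil and Gutman [GG] with Lück's determinant argument [L].

**Lemma 7.** For every $\varepsilon>0$ there is $g$ such that $f(S)\le\operatorname{def}(S)+\varepsilon|S|$ whenever $G[S]$ has girth greater than $g$.

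*Proof.* By the defect form of Hall's theorem, we can assign $d|S|-\operatorname{def}(S)$ edges to endpoints in $S$, their *owners*, so that each vertex owns at most $d$ edges. It suffices to find some $p$ at which these rows, restricted to the columns of $S$, have corank at most $\varepsilon|S|$.

Choose all coordinates of $p$ uniformly from $\{1,\dots,q\}$. Call $x\in S$ *bad* if it lies in more than $\Delta$ assigned edges, or if the vectors $p_x-p_y$ of the edges it owns are dependent. By the Schwartz–Zippel lemma, the expected number of bad vertices is at most $(2d/\Delta+d/q)|S|$. Fix $\Delta,q$ depending only on $d,\varepsilon$, and then fix $p$, so that at most $\varepsilon|S|/(2d)$ vertices are bad.

Let $A$ be the submatrix formed by the columns of the good vertices of $S$ and the rows they own. It has $m\le d|S|$ rows. It remains to show that $AA^T$ has nullity at most $\varepsilon m/(2d)$.

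For $\sigma\in\{\pm1\}^m$, form $A_\sigma$ by multiplying the entries of each row $e$ outside its owner's columns by $\sigma_e$. Then $\|A_\sigma\|^2\le L:=2d\Delta q^2$. Setting $\sigma=0$ gives a block diagonal matrix of full row rank. By multilinearity, a nonzero $m\times m$ minor of that matrix is the average of the corresponding minors of the $A_\sigma$. So we can fix $\sigma$ such that $A_\sigma$ has full row rank.

Now $A_\sigma A_\sigma^T$ is a positive definite integer matrix, so its determinant is at least 1. Hence, for $0<t<1$, at most $m\log L/\log(1/t)$ of its eigenvalues are below $t$.

The diagonal blocks of $A_\sigma^TA_\sigma$ do not depend on $\sigma$. Its block at an edge $xy$ is $\sigma_{xy}$ times that of $A^TA$, and its other blocks vanish. A closed walk of length at most $g$ in $G[S]$ uses each edge an even number of times. So $\operatorname{tr}(AA^T)^j=\operatorname{tr}(A_\sigma A_\sigma^T)^j$ for $j\le g$. Therefore
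$$\dim\ker AA^T\le\operatorname{tr}\Big(I-\frac{AA^T}L\Big)^g=\operatorname{tr}\Big(I-\frac{A_\sigma A_\sigma^T}L\Big)^g\le m\Big(\frac{\log L}{\log(1/t)}+\Big(1-\frac tL\Big)^g\Big).$$
Take $t$ small and then $g$ large. ∎

**Proposition 8.** For every $\varepsilon>0$ there is $g$ with the following property. If $H$ is fully stressed and $H[S]$ has girth greater than $g$, then $i(S)\ge(d-\varepsilon)|S|$.

*Proof.* Suppose $i(S)<(d-\varepsilon)|S|$. Put $a=\varepsilon/2$ and $r=\lceil1/a\rceil$, and take $g\ge2r+4$.

*Step 1: cleaning $S$.* At most $2d|S|/\Delta$ vertices of $S$ have degree greater than $\Delta$. For large $\Delta=\Delta(d,\varepsilon)$, removing them leaves a set on which $(d-a)|T|-i(T)$ is positive. Replace $S$ by a subset of this set that maximizes that function. The new $S$ is nonempty.

For $T\subseteq S$ let $j(T)=i(S)-i(S\setminus T)$. This counts the edges inside $T$ and the edges from $T$ to $V(H)\setminus S$. By maximality,
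$$j(T)\le(d-a)|T|\qquad\text{for all }T\subseteq S.\tag{3}$$
In particular, each vertex of $S$ has at most $d-1$ neighbours outside $S$, and so at least two inside.

*Step 2: choosing stars.* Call $w\in S$ *free* if it has at most $d-2$ neighbours outside $S$. Share each edge meeting $S$ equally among its ends in $S$. A vertex that is not free receives at least $d$. So (3) with $T=S$ shows that at least $a|S|/d$ vertices are free.

Greedily choose a set $I$ of free vertices at pairwise distance more than $2r+6$ in $H[S]$. We get $|I|\ge\eta|S|$ with $\eta=\eta(d,\varepsilon)>0$. For $w\in I$ pick a neighbour $v_w\in S$, and let $P_w$ consist of $v_w$ and its neighbours in $S$. The sets $P_w$ induce disjoint stars with no edges between them. Put $P=\bigcup_wP_w$ and $S'=S\setminus P$.

*Step 3: $\operatorname{def}(S')=d|S'|-i(S')$.* For $T\subseteq S'$ we have $i(S')-i(S'\setminus T)=j(T)+e(T,P)$, where $e(T,P)$ counts the edges between $T$ and $P$. We must show that this is at most $d|T|$. We may assume $H[T]$ is connected.

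If $e(T,P)\le1$, the bound follows from (3) and integrality. Otherwise, consider the ends in $T$ of the edges from $T$ to $P$. They are at pairwise distance more than $2r$ in $H[T]$, by the spacing of $I$ and the girth. The balls of radius $r$ around them in $H[T]$ are disjoint, and each has more than $r$ vertices. So $e(T,P)\le a|T|$, and (3) again gives the bound.

*Step 4: each star loses a dimension.* Let $u$ be a motion vanishing outside $S$. Its restriction to $P_w$ satisfies the equations of the $j(P_w)$ edges counted by $j$.

These equations are independent. To see this, assign each star edge to its leaf, and each edge leaving $S$ to its end in $P_w$. Every vertex gets at most $d$ edges, and the system is block triangular. So its solution space has dimension $d|P_w|-j(P_w)$.

Since $w$ is free, it occurs in at most $d-1$ of these equations. Hence there is a nonzero solution supported on $w$ alone. This solution is not the restriction of any such $u$, because Lemma 6 at $v_w$, applied to a nowhere-zero stress, would force $u_w=0$. The restrictions to $P_w$ therefore span at most $d|P_w|-j(P_w)-1$ dimensions.

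Finally, take $g$ large enough for Lemma 7 with error $\eta/2$. Since $i(S)=i(S')+\sum_wj(P_w)$, Steps 3 and 4 give
$$f(S)\le f(S')+\sum_{w\in I}\big(d|P_w|-j(P_w)-1\big)\le d|S|-i(S)-\tfrac\eta2|S|.$$
This contradicts $f(S)\ge d|S|-i(S)$. ∎

*Proof of Theorem 5.* If $Z(G)$ is nonempty, Proposition 8 with error $\varepsilon/2$ gives $e(Z(G))\ge(d-\varepsilon/2)\,v(Z(G))$, a contradiction. ∎

**Corollary 9.** For every $\varepsilon>0$ there is $g$ with the following property. If $H$ is fully stressed and deleting $k$ vertices leaves girth greater than $g$, then $\operatorname{rk}H\ge(d-\varepsilon)v(H)-dk$.

*Proof.* Let $S$ be the set of remaining vertices. Proposition 8, applied to the subsets of $S$, gives $\operatorname{def}(S)\le\varepsilon|S|/2$. Lemma 7 then gives $f(S)\le\varepsilon|S|$. The space of all motions has dimension at most $f(S)+dk$. ∎

## 4. Typical graphs

In Sections 4–6, $G$ is a graph on $V=[N]$ drawn from one of two models:

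- the *core model*: $G$ is uniform in $\mathcal K(N,M)$, with $M/N\to\rho\ge d$;
- the *regular model*: $G$ is uniform $k$-regular, with $k\ge2d$ and $M=kN/2$.

By passing to subsequences, it suffices to prove Theorem 2 in the core model.

We use standard facts about this model [PW, CW]. Whp the empirical degree distribution converges to $\mathrm{Po}(\lambda)$ conditioned to be at least $d+1$, and $\sum_v\exp(\deg v)=O(N)$. (In the multigraph version the degrees are independent truncated Poisson variables conditioned on an event of probability $\Theta(N^{-1/2})$, so Chebyshev's inequality gives both statements.) Given such degrees, $G$ is the configuration multigraph conditioned on being simple, an event whose probability is bounded below. The fraction of half-edges at light vertices tends to $\theta/d$. The regular model has no light vertices.

Define
$$\Phi_{c,h}(\alpha)=\mathbb E\big(\mathrm{Po}(c\alpha+h)-d\big)^+-\frac{c\alpha^2}2,\qquad \alpha_*=\psi_d(\lambda).$$

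**Lemma 10.** For the parameters in (1), $\theta<1$. The maximum of $\Phi_{c,0}$ on $[0,1]$ equals $(\rho-d)\psi_{d+1}(\lambda)$. It is attained at $\alpha_*$, and nowhere else except possibly $0$.

*Proof.* We have $\mathbb E(\mathrm{Po}(x)-d)^+=x\psi_d(x)-d\psi_{d+1}(x)$. Hence $\Phi_{c,0}(\alpha_*)=(\rho-d)\psi_{d+1}(\lambda)\ge0=\Phi_{c,0}(0)$.

The derivative $\Phi_{c,0}'(\alpha)=c(\psi_d(c\alpha)-\alpha)$ has the sign of $c-x/\psi_d(x)$ at $x=c\alpha$. The function $x/\psi_d(x)$ tends to infinity as $x\to0$. Its logarithmic derivative is $(1-\theta(x))/x$, where $\theta(x)=d\,\mathbb P(\mathrm{Po}(x)=d)/\psi_d(x)$ is strictly decreasing.

If $\theta(\lambda)\ge1$, then $\Phi_{c,0}$ would decrease strictly on $[0,\alpha_*]$, which is impossible. So $\theta<1$, and $\Phi_{c,0}$ first decreases, then increases until $\alpha_*$, and then decreases. ∎

This also shows that $c_d$ exceeds the threshold $\min_xx/\psi_d(x)$ for a nonempty core.

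A vertex of a subgraph $H\subseteq G$ is *plain in $H$* if it is light in $G$ and has degree 2 in $H$. Let $b(H)$ be the number of other vertices of $H$.

A *lasso with tip $w$* is either a cycle through $w$, or a cycle with a pendant path ending at $w$. We require all its vertices to be plain in it, except $w$ and the vertex of degree 3 if there is one.

For $U\subseteq V$ write $\operatorname{ex}(U)=\operatorname{ex}(G[U])$, and let $\partial U$ be the number of edges leaving $U$.

**Lemma 11.** There is $\delta>0$ such that whp $G$ is *typical*, meaning that the following hold.

- **(T1)** For each fixed $g$, only $o(N)$ vertices lie on cycles of length at most $g$. Any $o(N)$ vertices meet $o(N)$ edges, and all degrees are $O(\log N)$.
- **(T2)** For each fixed $\beta>0$ there is $\xi>0$ such that every $U$ with $\beta N\le|U|\le(1-\beta)N$ has $\partial U\ge\xi N$ and $\operatorname{ex}(U)\le\operatorname{ex}(G)-\xi N$.
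- **(T3)** Every subgraph $H$ on at most $\delta N$ vertices has $e(H)-v(H)\le b(H)/10$.
- **(T4)** Only $o(N)$ vertices are tips of lassos on at most $\delta N$ vertices.

*Proof.* We work in the configuration model. (T1) follows from the bound on the degrees, since the expected number of short cycles is $O(1)$.

A configuration multigraph with all degrees between 3 and $N^{0.02}$ is whp an edge expander [BKW]. This gives the first inequality in (T2). In the regular model the second follows from $\operatorname{ex}(U)=(k/2-d)|U|-\partial U/2$. For the core model it is proved in Section 8.

For (T3) and (T4), note that any $\ell\le3\delta N$ prescribed pairs of half-edges occur with probability at most $(2M-6\delta N)^{-\ell}$. Let $N_1$ be the number of light vertices. For small $\delta$, Lemma 10 gives
$$\frac{d(d+1)N_1}{2M-6\delta N}\le\theta'<1.$$
Give a path with $\ell$ edges the weight $(2M-6\delta N)^{-\ell}$. Summing a geometric series, the paths with light interior between two given half-edges have total weight at most $C/N$. Here $C$ stays bounded as $\delta\to0$.

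Suppose $H$ violates (T3). Let $B$ be its set of non-plain vertices and $b=|B|$. Discard the components of $H$ that are cycles of plain vertices. The rest splits into $e(H)-v(H)+b>1.1b$ paths, possibly closed, with ends in $B$ and light interior. In particular $b\ge1$. Keep $j=\lfloor1.1b\rfloor+1\le2b$ of these paths. They have at most $3\delta N$ edges in total.

Let $\operatorname{vol}B$ be the degree sum of $B$. We have $(\operatorname{vol}B)^{2j}\le(2j)!\exp(\operatorname{vol}B)$ and $\sum_{|B|=b}\exp(\operatorname{vol}B)\le(CN)^b/b!$. So the expected number of such path systems is at most
$$\sum_{|B|=b}\frac{(\operatorname{vol}B)^{2j}}{j!}\Big(\frac CN\Big)^j\le\frac{(CN)^b}{b!}\Big(\frac{2jC}N\Big)^j\le\Big(C'\,(b/N)^{1/10}\Big)^b.$$
For small $\delta$, the sum over $1\le b\le\delta N$ is $o(1)$. This proves (T3).

Similarly, the expected number of lassos in (T4) is at most
$$\frac CN\sum_w(\deg w)^2+\frac{C^2}{N^2}\sum_{w,z}\deg w\,(\deg z)^3=O(1).\qquad∎$$

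Call a vertex of $H$ *special* if it is not plain and has degree at most 2 in $H$. We will use this consequence of (T3).

- **(T3′)** A connected subgraph with at most $\delta N$ vertices, at most three of them special, has at most one cycle.

Indeed, summing $\deg_H-2$ over the vertices gives $b(H)\le2(e(H)-v(H))+6$. Then (T3) gives $e(H)-v(H)\le3/4$.

## 5. Three lemmas on typical graphs

In this section $G$ is typical and $N$ is large. A cluster is *giant* if it omits at most $\delta N/3$ vertices of $V$.

**Lemma 12 (a stress spreads everywhere).** Let $G^*$ be a simple graph obtained from $G$ by contracting a matching and deleting vertices and edges, with at most $\log N$ operations in all. If $G^*$ is dependent, then all but $o(N)$ edges of $G$ are stressed edges of $G^*$.

*Proof.* Name each contracted vertex after one of its ends. Let $Z=Z(G^*)$ and $U=V(Z)$. Since $Z$ has minimum degree at least 3, undoing the contractions gives $H\subseteq G$ with $v(H)\le2|U|$ and $e(H)-v(H)\ge|U|/2$. So (T3) forces $|U|>\delta N/2$.

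By (T1) and Corollary 9, $\operatorname{rk}Z\ge d|U|-o(N)$. Since $\operatorname{rk}G^*\le dN$, (R2) gives
$$e(G^*)-e(Z)\le d(N-|U|)+o(N).\tag{4}$$
The graphs $G$ and $G^*$ differ in $o(N)$ edges. So (4) implies $\operatorname{ex}(U)\ge\operatorname{ex}(G)-o(N)$. By (T2), $|U|=N-o(N)$, and then the right side of (4) is $o(N)$. ∎

**Lemma 13 (absorption).** If $G$ has a giant cluster, then $G$ is rigid.

*Proof.* Let $X$ be a maximal giant cluster, and suppose $C$ is a component of $G-X$. By (R3), each vertex of $C$ has at most $d-1$ neighbours in $X$. So it has degree at least 2 in $C$, with equality only if it is light. Thus $C$ has no special vertex. By (T3′), $C$ is a light cycle $v_1\dots v_\ell$.

Each $v_j$ has exactly $d-1$ neighbours in $X$. These neighbours are all distinct, since $C$ together with a common neighbour would violate (T3′).

A motion vanishing on $X$ satisfies a square system of $d\ell$ equations on $C$. To show that this system is generically nonsingular, it suffices to find one configuration where it is.

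Place the $v_j$ with no three collinear. Choose vectors $z_j$ with $z_j$ not orthogonal to the edge $v_jv_{j+1}$ (indices mod $\ell$), and with $z_1$ orthogonal to the edge $v_\ell v_1$. Place the neighbours of $v_j$ in $X$ so that their edges force $u_{v_j}=t_jz_j$ for a scalar $t_j$. The edge $v_\ell v_1$ gives $t_\ell=0$. The other edges of $C$ then give $t_{\ell-1}=\dots=t_1=0$ in turn.

So every motion vanishing on $X$ vanishes on $C$. Hence $X\cup V(C)$ is a cluster, a contradiction. ∎

**Lemma 14 (global absorption).** Let $G$ be rigid with no light cycle. Let $\bar G\supseteq G$ be a graph on $V$ satisfying (2). If $\bar G-w$ has a giant cluster for all but $o(N)$ vertices $w$, then $\bar G$ is complete.

*Proof.* We begin with a claim.

*Claim.* Suppose $\bar G-w$ is not rigid and has a maximal giant cluster $X$. Then $G-X$ contains a lasso with tip $w$. Its plain vertices other than $w$ each have exactly $d-1$ $G$-neighbours in $X$.

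Suppose all $G$-neighbours of $w$ were in $X$. A motion of $\bar G-w$ vanishing on $X$ would then extend, by $u_w=0$, to a motion of the rigid graph $G$. So $\bar G-w$ would be rigid. Hence $w$ is not isolated in its component $L$ of $G-X$.

As in Lemma 13, every other vertex of $L$ has degree at least 2 in $L$. Equality holds only if it is light and has $d-1$ $G$-neighbours in $X$. So only $w$ can be special, and $L$ has at most one cycle by (T3′). Since only $w$ can be a leaf, $L$ is a lasso. This proves the claim.

By the claim, (T4) and (2), all but $o(N)$ vertices are simplicial in $\bar G$. By (T1) and (T2), some set of $N-o(N)$ of these is connected in $G$. Adjacent simplicial vertices have the same closed neighbourhood, so this set is a clique of $\bar G$. Hence $\bar G-w$ has a giant cluster for *every* $w$.

Suppose some $\bar G-w$ is not rigid. Take $X$ and the lasso from the claim, and let $C$ be its cycle. At most one vertex of $C$ is $w$ or has degree 3 in the lasso. So $C$ contains adjacent plain vertices $v,v'\ne w$.

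We show that $v$ is simplicial in $\bar G$. If not, then by (2) and the claim, $v$ is the tip of a lasso $L'$ on at most $\delta N/3$ vertices. Since $v$ is light and there is no light cycle, the cycle of $L'$ avoids $v$. Then $C\cup L'$ is connected, has two cycles, and has at most one special vertex. This contradicts (T3′).

The same argument applies to $v'$. So $v$ and $v'$ have the same closed neighbourhood in $\bar G$. By (T3′) they have no common $G$-neighbour in $X$. Thus $v$ has at least $2d-2\ge d$ $\bar G$-neighbours in $X$, contradicting the maximality of $X$.

So every $\bar G-w$ is rigid, and every vertex is simplicial. As $\bar G$ is connected, it is complete. ∎

## 6. Proofs of Theorems 2 and 4

In the core model, let $e$ be a uniform non-edge of $G$. Let $G^+$ be uniform in $\mathcal K(N,M+1)$, and let $e^+$ be a uniform edge of $G^+$. Then $(G+e,e)$ has the law of $(G^+,e^+)$ conditioned on neither end of $e^+$ being light. This event has probability at least $1-2\theta/d-o(1)$, which is bounded below. Hence:

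**(E)** Any event that holds whp for $(G^+,e^+)$ holds whp for $(G+e,e)$. The event may involve additional independent randomness.

**Proof of Theorem 2(a).** By Lemma 12 and (E), whp either $G+e$ is independent or $e$ is linked in $G$.

If $G$ is dependent or $M\ge dN-D$, then $G+e$ is dependent for every $e$. So, outside an event of probability $o(1)$, such a $G$ has all but $o(N^2)$ pairs linked. It is then rigid by (R4) and Lemma 13.

Thus whp $G$ is independent or rigid, which is the assertion. ∎

**Proof of Theorem 2(b).** Hendrickson's theorem shows that $M>dN-D$ is necessary. A light cycle $C$ meets at most $d\,v(C)$ edges. After deleting one of them there is a nonzero motion vanishing off $C$. This motion is nontrivial, because whp linearly many vertices are not light. So a light cycle also rules out global rigidity.

For the converse let $M>dN-D$. Whp $G$ is typical, rigid and dependent. Let $t\to\infty$ sufficiently slowly, and choose independent uniform vertices $w,y_1,\dots,y_t$. By (T1), the degree distribution and Lemma 12, whp all of the following hold, both in $G$ and in $G^+$:

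- the chosen vertices are at pairwise distance at least 4, and none lies in a triangle;
- the number $\ell$ of light $y_i$ exceeds $\deg w$;
- every $y_i$ meets a stressed edge.

Form $G^*$ from $G$ by contracting each light $y_i$ into its least neighbour and deleting $w$. Form $(G^+)^*$ in the same way. These operations raise $\operatorname{ex}$ by $(d-1)\ell+d-\deg w>0$, so $(G^+)^*$ is dependent.

By Lemma 12, whp $e^+$ is a stressed edge of $(G^+)^*$. Also, whp neither end of $e^+$ is within distance 1 of a chosen vertex. By (E), whp $(G+e)^*=G^*+e$ and $e$ is linked in $G^*$. By (R4), whp $G^*$ has a giant cluster.

Now suppose $G$ is not globally rigid, and fix $\bar G$ as in Section 2, depending only on $G$. Let $y_i$ be light. Deleting a stressed edge at $y_i$ leaves a rigid graph in which $y_i$ has degree $d$. So $G-y_i$ is rigid, and by (2), $y_i$ is simplicial in $\bar G$. It follows that $G^*\subseteq\bar G-w$.

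Thus, outside an event of probability $o(1)$, $\bar G-w$ has a giant cluster for all but $o(N)$ vertices $w$. Since $\bar G$ is not complete, Lemma 14 shows that $G$ has a light cycle. ∎

**Proof of Theorem 4.** The case $(d,k)=(2,4)$ is proved in [JSS], so we exclude it. Choose independently a uniform vertex $w$ and uniform oriented edges $ab$ and $xy$.

The graph $G-w-xy$ has at least $kN/2-k-1$ edges. For large $N$ this exceeds $d(N-1)-D$; when $k=2d$ we use $D>d+1$ for $d\ge3$. So this graph is dependent. By Lemma 12, whp $a$ and $b$ are linked in $G-w-ab-xy$.

Whp $a,b,x,y$ are distinct and span only the two chosen edges. On such triples, the switching
$$(G,\,ab,\,xy)\ \longmapsto\ (G-ab-xy+ax+by,\ ax,\ by)$$
is a measure-preserving involution. It does not change the graph left after the two chosen edges are deleted. So whp $a$ and $x$ are also linked in $G-w-ab-xy$, and hence in $G-w$.

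Since $G$ is regular, $a$ and $x$ are independent uniform vertices. By (R4), whp $G-w$ has a giant cluster for all but $o(N)$ vertices $w$. Lemma 13 gives rigidity. There are no light cycles, so if $G$ were not globally rigid, its supergraph $\bar G$ would contradict Lemma 14. ∎

## 7. The random graph process

Given its vertex set and its number of edges, $K_m$ is uniform among the graphs of minimum degree at least $d+1$ with these data (see [GP, Theorem 2.2]).

A standard first moment bound gives $\beta>0$ such that whp $G_{\lfloor c_dn\rfloor}$ contains

- no copy of $K_4$ minus an edge, and
- no subgraph of minimum degree at least 3 on fewer than $\beta n$ vertices.

**Proof of Theorem 1.** *Location of $\tau$.* The known size of the core gives $\tau\le(c_d/2+o(1))n$.

For the lower bound we argue as in [KMT]. Since $v(K_\tau)\ge\beta n$, whp more than $D$ of the next $\log n$ edges fall inside $K_\tau$. This creates a subgraph with $\operatorname{ex}>0$. By [CSW, FR], whp no such subgraph exists before time $(c_d/2-o(1))n$. So $\tau=(c_d/2+o(1))n$. In particular $K_{\tau-1}\ne\emptyset$, since $c_d$ exceeds the core threshold.

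We obtain $K_m$ from $K_{m+1}$ by deleting the new edge, if present, and then repeatedly deleting vertices of degree at most $d$. So $\operatorname{ex}(K_{m+1})\le\operatorname{ex}(K_m)+1$. Thus whp $s(K_{\tau-1})=-1$ and $s(K_\tau)=0$.

*Transfer to the hitting time.* Let $A_m^j$ be the event that $v(K_m)\ge\beta n$ and $s(K_m)=j$. Let $R_m$ be the event that $A_m^0$ holds and $K_m$ is rigid. By Theorem 2(a), $\mathbb P(A_m^0)\le2\,\mathbb P(R_m)$ for all $m$ when $n$ is large.

On $R_m$ the graph $G_m$ is independent, by (R1). With conditional probability at least $\beta^2/2$ the next edge falls inside $K_m$, and then $G_{m+1}$ is dependent. The process passes from independent to dependent only once. Hence $\sum_m\mathbb P(R_m)\le2/\beta^2$.

An edge added inside the core does not change the core's vertex set. So $\frac12\beta^2\,\mathbb P(A_m^{-1})\le\mathbb P(A_{m+1}^0)$. Altogether,
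$$\sum_m\big(\mathbb P(A_m^0)+\mathbb P(A_m^{-1})\big)=O(1).$$
By conditional uniformity and a union bound, every property that holds whp in $\mathcal K(N,dN-D)$ holds whp for $K_\tau$. The same is true for $\mathcal K(N,dN-D-1)$ and $K_{\tau-1}$. So whp $K_\tau$ is minimally rigid and $K_{\tau-1}$ is typical.

*Rigid subgraphs.* The extended core of $G_\tau$ is rigid by (R1).

Let $H\subseteq G_\tau$ be rigid with at least four vertices. Repeatedly delete a vertex of degree $d$ while more than $\max(4,d+1)$ vertices remain. This preserves rigidity. A rigid graph with between 4 and $\max(4,d+1)$ vertices contains $K_4$ minus an edge, so we never reach that size. Larger rigid graphs have minimum degree at least $d$. So we stop at a rigid graph $H'$ of minimum degree at least $d+1$. Thus $H'$ lies in the core and $H$ lies in the extended core. This proves (b).

If $H\subseteq G_{\tau-1}$, then $H'\subseteq K_{\tau-1}$, $v(H')\ge\beta n$, and $\operatorname{ex}(H')\ge-D>\operatorname{ex}(K_{\tau-1})$. By (T2), $V(H')$ is a giant cluster of $K_{\tau-1}$. Lemma 13 makes $K_{\tau-1}$ rigid, contradicting $s(K_{\tau-1})=-1$. This proves (a). ∎

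**Proof of Corollary 3.** For (a), pass to a subsequence on which $2m/n\to c$. If $c<c_d$, then whp $m<\tau$, and $G_m\subseteq G_\tau$ is independent. If $c\ge c_d$, apply Theorem 2(a) to the core and use (R1). The same argument gives (b).

For (c), by Theorem 2(b) we need the probability that the core has no light cycle. In the configuration model, the usual factorial moment computation shows that the numbers of light cycles of lengths $j\ge3$ converge to independent Poisson variables of means $\theta^j/(2j)$. They are asymptotically independent of the numbers of loops and double edges.

Long light cycles are negligible. Those of length between $J$ and $\delta N$ have expected number at most $\sum_{j\ge J}\theta'^{\,j}$. A longer one contains a path of $\lfloor\delta N\rfloor$ light vertices, which has probability $O(N\theta'^{\,\delta N})$. So the probability of no light cycle tends to
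$$\exp\Big(-\sum_{j\ge3}\frac{\theta^j}{2j}\Big)=\sqrt{1-\theta}\,\exp\Big(\frac\theta2+\frac{\theta^2}4\Big).\qquad∎$$

## 8. The remaining inequality in (T2)

This section is purely combinatorial. For a multigraph $H$ put $\nu(H)=\max_U\operatorname{ex}(H[U])$, where a loop counts as one edge.

Let $\mathbb G_n(c,h)$ be the random multigraph on $[n]$ with $\mathrm{Po}(c/(2n))$ arcs on each ordered pair in $[n]^2$, and $\mathrm{Po}(h)$ further loops at each vertex, all independently. Directions are ignored when computing $\nu$.

The next lemma uses the Aizenman–Sims–Starr scheme [ASS], with random loops playing the role of pinning as in [CEGHR].

**Lemma 15.** For $c,h>0$, we have $\mathbb E\,\nu(\mathbb G_n(c,h))\le n\max_{[0,1]}\Phi_{c,h}+o(n)$.

*Proof.* The function $\operatorname{ex}$ is supermodular, so it has a largest maximizer $W(H)$. Adding an edge or loop raises $\nu$ by 1 if it lies inside $W(H)$, and by 0 otherwise. In both cases $W$ can only grow.

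Let $H$ be defined like $\mathbb G_n(c,h)$, but with arc intensity $c/(2n+2)$. Put $\alpha=|W(H)|/n$. We obtain $\mathbb G_n(c,h)$ by adding $\mathrm{Po}(c/2+o(1))$ uniform arcs to $H$. So
$$\mathbb E\nu(\mathbb G_n)\ge\mathbb E\nu(H)+\tfrac c2\,\mathbb E\alpha^2-o(1).$$

We obtain $\mathbb G_{n+1}(c,h)$ by adding to $H$ a vertex with $l\sim\mathrm{Po}(h+o(1))$ loops and $k\sim\mathrm{Po}(c+o(1))$ edges to uniform vertices $y_1,\dots,y_k$. Let $H_j$ be $H$ with loops added at $y_1,\dots,y_j$. Separating sets according to whether they contain the new vertex gives
$$\nu(\mathbb G_{n+1})-\nu(H)=\big(\#\{j:y_j\in W(H_{j-1})\}+l-d\big)^+.$$

The graph $H$ already has $\mathrm{Po}(hn)$ uniformly placed loops. So adding a fixed number of further uniform loops changes its law by $o(1)$ in total variation. Since $W$ only grows, $\mathbb E|W(H_j)\setminus W(H)|=o(n)$ for fixed $j$. We may therefore replace $W(H_{j-1})$ by $W(H)$ above, with error $o(1)$ in expectation, as the increment is at most $k+l$. Thus
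$$\mathbb E\nu(\mathbb G_{n+1})=\mathbb E\nu(H)+\mathbb E\big(\mathrm{Po}(c\alpha+h)-d\big)^++o(1).$$
Subtracting gives $\mathbb E\nu(\mathbb G_{n+1})-\mathbb E\nu(\mathbb G_n)\le\max\Phi_{c,h}+o(1)$. Sum over $n$. ∎

For $0<\gamma<1$ define
$$F_\gamma(H)=\max_U\Big(\operatorname{ex}(H[U])+\frac\gamma2\,\partial U\Big)-\operatorname{ex}(H)\ \ge0.$$

**Lemma 16.** In the core model, for every $\varepsilon>0$ there is $\gamma>0$ such that whp $F_\gamma(G)\le\varepsilon\gamma N$.

This completes (T2). If $\partial U\ge\xi N$, then taking $\varepsilon=\xi/4$ gives $\operatorname{ex}(U)\le\operatorname{ex}(G)-\gamma\xi N/4$.

*Proof.* Take $c$ from (1). Let $K$ be the core of $\mathbb G=\mathbb G_n(c,0)$. We first bound $\mathbb EF_\gamma(K)$ by turning a few random edges into loops.

Fix $\eta>0$. Put $\alpha_0=1$ and $\alpha_{j+1}=\psi_d(c\alpha_j)$. This sequence decreases to the largest fixed point, which is $\alpha_*$. Fix $\ell$ with $\alpha_\ell<\alpha_*+\eta$.

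Mark each arc of $\mathbb G$ independently with probability $\gamma$. Let $Y$ be the set of roots of complete $d$-ary trees of depth $\ell$ in the undirected graph of unmarked arcs. Form $\mathbb G'$ by deleting every marked arc $(x,y)$, and putting a loop at $x$ in its place if $y\in Y$.

*Upper bound on $\nu(\mathbb G')$.* By local convergence of $\mathbb G$ to the $\mathrm{Po}(c)$ Galton–Watson tree, whp $|Y|\le(\alpha_*+\eta)n$. Given the unmarked arcs, the numbers of new loops at the vertices are independent $\mathrm{Po}(\gamma c|Y|/(2n))$ variables. By monotonicity and Lemma 15,
$$\mathbb E\nu(\mathbb G')\le n\max_\alpha\Phi_{c(1-\gamma),\,\gamma c(\alpha_*+\eta)/2}(\alpha)+o(n).$$

The $\gamma$-derivative at $\gamma=0$ of the function being maximized is
$$\psi_d(c\alpha)\Big(\frac{c(\alpha_*+\eta)}2-c\alpha\Big)+\frac{c\alpha^2}2.$$
This equals $0$ at $\alpha=0$ and $c\eta\alpha_*/2$ at $\alpha=\alpha_*$. By Lemma 10 and compactness, the maximizers approach $\{0,\alpha_*\}$ as $\gamma\to0$. Also $\mathbb E\operatorname{ex}(K)=n\Phi_{c,0}(\alpha_*)+o(n)$. So for small $\gamma$,
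$$\mathbb E\nu(\mathbb G')\le\mathbb E\operatorname{ex}(K)+c\eta\gamma n+o(n).\tag{5}$$

*Lower bound on $\nu(\mathbb G')$.* Condition on the undirected multigraph $\mathbb G$, and let $U\subseteq V(K)$ attain $F_\gamma(K)$. Let $e(U)$ be the number of edges inside $U$, and compute $\partial U$ in $K$. In expectation, $\gamma\,e(U)$ edges inside $U$ are deleted.

Consider an edge $xy$ of $K$ with $x\in U$ whose $(\ell+1)$-neighbourhood is a tree. The tree condition excludes $o(n)$ edges in expectation. With probability $\gamma/2$ this edge is marked and directed from $x$ to $y$. Since $K$ has minimum degree at least $d+1$, the vertex $y$ is the root of a complete $d$-ary tree of depth $\ell$ in $K-xy$. Independently, that tree is unmarked with probability at least $1-2d^\ell\gamma$. When both events occur, $x$ gains a loop.

There are $2e(U)+\partial U\le2e(K)$ incidences between $U$ and edges of $K$, and $\mathbb Ee(K)\le cn/2$. Adding up the gains and losses gives
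$$\mathbb E\nu(\mathbb G')\ge\mathbb E\Big[\operatorname{ex}(K[U])+\frac\gamma2\,\partial U\Big]-cd^\ell\gamma^2n-o(n).$$
Together with (5), this yields $\mathbb EF_\gamma(K)\le2c\eta\gamma n+o(n)$ for small $\gamma$.

*Transfer to $G$.* Choose $n$ with $\psi_{d+1}(\lambda)n\sim N$. Given its degrees, $K$ is a configuration multigraph, and its degree distribution and mean degree have the same limits as those of $G$ [CW]. So whp the two sorted degree sequences are at $\ell^1$-distance $o(N)$. The corresponding configuration multigraphs can then be coupled to differ in $o(N)$ vertices and edges.

Changing one edge or one isolated vertex changes $F_\gamma$ by $O(1)$. So the bound on the mean passes to the configuration model with the degrees of $G$. By Azuma's inequality, $F_\gamma$ is whp within $o(N)$ of its mean there. This persists after conditioning on simplicity.

Thus whp $F_\gamma(G)\le3c\eta\gamma N/\psi_{d+1}(\lambda)$. Choosing $\eta$ small proves the lemma. ∎
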